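\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\F}{\mathbf F}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{props}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Negative Orlicz-Sobolev norms and the John condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the negative norm theorem in Orlicz-Sobolev spaces holds on a bounded domain if and only if it is a John domain. We also determine, for each single exponent $1<p<\infty$, all bounded domains which support the Ne\v cas inequality in $L^p$. They are those which satisfy the John condition when the distance to the boundary is replaced with a capacitary distance. No separation, thickness or topological hypothesis is made. An application to the pressure of non-Newtonian fluids is given.
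\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded domain in $\rn$, $n\ge2$, let $1<p<\infty$, and let $p'=\frac p{p-1}$. For $u\in L^1(\Omega)$, denote by $u_\Omega$ its mean value, and set
\[
\|\nabla u\|_{W^{-1,p}(\Omega)}=\sup_{\varphi\in C_0^\infty(\Omega,\rn)}\frac{\int_\Omega u\Div\varphi\,dx}{\|\nabla\varphi\|_{L^{p'}(\Omega)}}.
\]
A theorem of Ne\v cas \cite{Ne} asserts that, if $\Omega$ is a Lipschitz domain, then
\begin{equation}\label{necas}
\|u-u_\Omega\|_{L^p(\Omega)}\le C\|\nabla u\|_{W^{-1,p}(\Omega)}\qquad\text{for every }u\in L^p(\Omega).
\end{equation}
The reverse inequality is elementary on any domain. Inequality \eqref{necas} is dual to the solvability of the divergence equation in $W_0^{1,p'}(\Omega,\rn)$. For $p=2$ it is the inf-sup condition of the Stokes problem.

Breit and Cianchi \cite[Theorem 3.1]{BC} extended \eqref{necas} to pairs of Orlicz norms tied by two balance conditions, on domains with the cone property. With Diening, they proved that these conditions are necessary on such domains \cite{BCD}. The question which remains is that of the admissible domains.

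John domains support \eqref{necas}, by a result of Acosta, Dur\'an and Muschietti \cite{ADM}. The case of a single Young function in $\Delta_2\cap\nabla_2$ follows from \cite{DRS}. Converse results have been obtained in \cite{ADM}, by Jiang, Kauranen and Koskela \cite{JKK}, and by Jiang and Kauranen \cite{JK}. All of them assume the separation property of Buckley and Koskela \cite{BK}. For $p'\le n$ this assumption cannot simply be dropped, since deleting a closed set of zero capacity does not affect \eqref{necas}, but may destroy the John condition. Russ \cite[Question 3]{Ru} asked for a characterization of the domains where the divergence equation is solvable. To our knowledge, none was available for general domains, even for $p=2$.

We give such a characterization. Theorem \ref{main}, Section \ref{sec3}, states that the conclusion of \cite[Theorem 3.1]{BC} holds on $\Omega$ if and only if $\Omega$ is a John domain. In fact, inequality \eqref{necas} for just one $p<n'$ forces the John condition. Theorem \ref{mainp} settles every exponent: \eqref{necas} holds if and only if $\Omega$ satisfies the John condition with respect to the $p'$-capacitary distance to its complement.

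Necessity comes from a comparison between exponential and polynomial growth of volume. The main difficulty in the sufficiency part is that the cubes along a capacitary John curve may meet the complement of $\Omega$ in an arbitrary set of small capacity. We remove this set from the equation for $\partial_ju$ by cut-off functions elongated in the $j$-th direction, and sum the resulting errors over all scales, at the critical exponent, by a stopping time argument. Section \ref{sec4} contains a consequence for the pressure in fluid mechanics.

\section{Orlicz spaces, capacities and John domains}

We refer to \cite{RR} for Orlicz spaces. A Young function is a convex, left-continuous function $A:[0,\infty)\to[0,\infty]$, with $A(0)=0$, which is not constant in $(0,\infty)$. Its conjugate is $\widetilde A(t)=\sup_{s\ge0}(st-A(s))$. The space $L^A(\Omega)$ carries the norm
\[
\|u\|_{L^A(\Omega)}=\inf\Big\{\lambda>0:\int_\Omega A(|u|/\lambda)\,dx\le1\Big\}.
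\]
The quantity $\|\nabla u\|_{W^{-1,A}(\Omega)}$ is defined as above, with $L^{\widetilde A}$ in place of $L^{p'}$. If $\widetilde A$ is finite-valued, then $L^A$ is the dual of the closure of $L^\infty$ in $L^{\widetilde A}$. Hence, by the Hahn-Banach theorem, whenever the negative norm is finite there is a matrix field $\F$, with rows $\F^j$, such that
\begin{equation}\label{HB}
\partial_ju=\Div\F^j\ \text{ in }\Omega\ \ (j=1,\dots,n),\qquad\|\F\|_{L^A(\Omega)}\le\|\nabla u\|_{W^{-1,A}(\Omega)}.
\end{equation}
We abbreviate these equations as $\nabla u=\Div\F$. We write $f^*$ for the decreasing rearrangement of $f$, and $Mf$ for its maximal function over cubes. The space $W_0^{1,q}(\Omega)$ is the closure of $C_0^\infty(\Omega)$.

Cubes have sides parallel to the axes, $\ell(Q)$ is the side of $Q$, and $Q(x,r)=x+[-r,r]^n$. Given $1<q<\infty$, define
\[
\Theta_q(Q)=\inf\Big\{\frac1{|Q|}\int_{\rn}\big(|\eta|^q+\ell(Q)^q|\nabla\eta|^q\big)dx:\ \eta\in C_0^\infty(\rn),\ \eta>1\text{ on }\overline Q\setminus\Omega\Big\}.
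\]
We call $Q$ \emph{$\alpha$-clear} if $\Theta_q(Q)<\alpha$. Plainly, $|Q\setminus\Omega|\le\Theta_q(Q)|Q|$, and
\begin{equation}\label{mono}
|Q'|\,\Theta_q(Q')\le|Q|\,\Theta_q(Q)\qquad\text{if }Q'\subset Q.
\end{equation}
If $\varphi$ is Lipschitz continuous and compactly supported in $\Omega$, then
\begin{equation}\label{mazya}
\Theta_q(Q)\Big|\fint_Q\varphi\Big|^q\le C\ell(Q)^q\fint_Q|\nabla\varphi|^q.
\end{equation}
This inequality of Maz'ya \cite{Ma} follows on testing $\Theta_q(Q)$ with an extension of $1-\varphi/\fint_Q\varphi$, and using the Poincar\'e inequality.

For $0<\alpha\le\frac12$, the \emph{capacitary distance} (compare \cite[Problem 8]{Ma2}) is
\[
d_{q,\alpha}(x)=\inf\{r>0:\Theta_q(Q(x,r))\ge\alpha\}\qquad\text{for }x\in\Omega.
\]
Since $\Theta_q(Q(x,r))$ is upper semicontinuous in $(x,r)$, the infimum is attained, and $d_{q,\alpha}$ is lower semicontinuous. Moreover, $\rho\le d_{q,\alpha}\le\diam\Omega$, where $\rho$ is the distance to $\partial\Omega$ in the maximum norm. By Morrey's inequality,
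\begin{equation}\label{morrey}
\text{if $q>n$ and $\alpha\le\alpha(n,q)$, then $\alpha$-clear cubes have closure in $\Omega$, and $d_{q,\alpha}=\rho$.}
\end{equation}

We say that $\Omega$ is a \emph{$(q,\alpha)$-John domain} if there are $x_0\in\Omega$ and $c_J\in(0,1)$ such that every $x\in\Omega$ is joined to $x_0$ by a curve $\gamma:[0,l]\to\Omega$, parametrized by arc length, with $\gamma(0)=x$ and
\begin{equation}\label{john}
d_{q,\alpha}(\gamma(t))\ge c_J\,t\qquad\text{for }0\le t\le l.
\end{equation}
With $\rho$ in place of $d_{q,\alpha}$, this is the usual definition of a John domain.

Finally, for odd $P$, the cubes $2^{-k}(z+[0,P)^n)$, with $z\in\mathbb Z^n$ and $k\in\mathbb Z$, split into $P^n$ dyadic lattices, each a product of one-dimensional lattices (see \cite{LN} for $P=3$). Indeed, passing to children doubles $z$ modulo $P$. We fix the lattices arising from all odd $P\le P(n)$, and call their cubes \emph{dyadic}. If $P(n)$ is large, then every cube $Q$ contains a dyadic cube of measure at least $\frac9{10}|Q|$.

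\section{The negative norm theorem and the John condition}\label{sec3}

The balance conditions of \cite{BC} for two Young functions $A$ and $B$ read
\begin{equation}\label{bal}
t\int_0^t\frac{B(s)}{s^2}\,ds\le A(ct),\qquad t\int_0^t\frac{\widetilde A(s)}{s^2}\,ds\le\widetilde B(ct)\qquad\text{for }t\ge0,
\end{equation}
for some $c>0$.

\begin{theorem}\label{main}
Let $\Omega$ be a bounded domain in $\rn$, $n\ge2$. The following facts are equivalent.

\noindent{\rm(i)} $\Omega$ is a John domain.

\noindent{\rm(ii)} For every pair $A,B$ satisfying \eqref{bal}, there is a constant $C$ such that
\begin{equation}\label{orl}
\|u-u_\Omega\|_{L^B(\Omega)}\le C\|\nabla u\|_{W^{-1,A}(\Omega)}\qquad\text{for every }u\in L^1(\Omega).
\end{equation}
{\rm(iii)} Inequality \eqref{necas} holds for some $p\in(1,n')$.

The constant in \eqref{orl} depends only on $n$, $c$ and the John constant of $\Omega$.
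\end{theorem}

\begin{remark}
As in \cite[Remark 3.2]{BC}, conditions \eqref{bal} are only needed near infinity, at the price of a constant depending also on $A$, $B$ and $|\Omega|$. In this form they are necessary for \eqref{orl} on any bounded domain. Indeed, let $v$ be an integrable vector field, supported in a cube $Q\Subset\Omega$, whose symmetric gradient $\mathcal Ev$ is in $L^A$. Second derivatives of $v$ are combinations of first derivatives of $\mathcal Ev$. Thus \eqref{orl} gives $\|\nabla v_\varepsilon\|_{L^B}\le C\|\mathcal Ev\|_{L^A}$ for the mollifications $v_\varepsilon$, and $v\in BV$. The singular part of $Dv$ is skew-symmetric and of rank one \cite{Al}, hence vanishes. So $\|\nabla v\|_{L^B}\le C\|\mathcal Ev\|_{L^A}$, and this Korn inequality implies \eqref{bal} near infinity \cite[Section 3]{BCD}.
\end{remark}

The domains which support one prescribed Lebesgue inequality are described next.

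\begin{theorem}\label{mainp}
Let $n\ge2$, $1<p<\infty$ and $q=p'$. There is $\alpha_0=\alpha_0(n,p)>0$ such that, for every bounded domain $\Omega$ in $\rn$, the following facts are equivalent.

\noindent{\rm(i)} Inequality \eqref{necas} holds.

\noindent{\rm(ii)} Every $f\in L^q(\Omega)$ with $f_\Omega=0$ is the divergence of some $v\in W_0^{1,q}(\Omega,\rn)$.

\noindent{\rm(iii)} $\Omega$ is a $(q,\alpha)$-John domain for some $\alpha\le\alpha_0$.

\noindent{\rm(iv)} $\Omega$ is a $(q,\alpha)$-John domain for every $\alpha\in(0,\frac12]$.

Under {\rm(iii)}, the constant in \eqref{necas} depends only on $n$, $p$ and $c_J$.
\end{theorem}

Let $p_\Omega\in[1,\infty]$ be the infimum of the exponents for which \eqref{necas} holds.

\begin{corollary}\label{cor}
Inequality \eqref{necas} holds for every $p\in(p_\Omega,\infty)$. One has $p_\Omega=1$ if $\Omega$ is a John domain, and $p_\Omega\ge n'$ otherwise. Moreover, assume that $A(t)/t^{p_1}$ is non-decreasing and $A(t)/t^{p_2}$ is non-increasing, with $1<p_1\le p_2<\infty$. Then inequality \eqref{orl}, with $B=A$ and for $u\in L^A(\Omega)$, holds if $p_1>p_\Omega$, and fails if $p_2<p_\Omega$.
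\end{corollary}

\begin{example}
Every $p_0\in[n',\infty)$ equals $p_\Omega$ for some $\Omega$. Set $q_0=p_0'$, and let $H\subset[0,1]^n$ be a compact set of positive and finite $(n-q_0)$-dimensional Hausdorff measure. Its $q$-capacity vanishes precisely when $q\le q_0$. In a ball, take disjoint closed cubes $Q_i$ converging to a boundary point. Divide $Q_i$ into $i^n$ equal cubes, and delete a scaled copy of $H$ from each of them. The resulting domain has the same space $W_0^{1,q_0}$ as the ball, so that \eqref{necas} holds for $p_0$. If $q>q_0$ and $\alpha$ is small, then $d_{q,\alpha}\le\ell(Q_i)/i$ in $Q_i\cap\Omega$. Hence \eqref{john} fails for points near the centre of $Q_i$, for large $i$, and \eqref{necas} fails for every $p<p_0$.
\end{example}

\begin{remark}
On domains which are not John, we prove \eqref{necas} only for functions known to be in $L^p(\Omega)$, which is the form equivalent to the solvability of the divergence equation. Apart from the cases covered by Theorem \ref{mainp} and Corollary \ref{cor}, we do not characterize the domains supporting \eqref{orl} for one individual pair $A,B$.
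\end{remark}

Our sufficiency proofs rest on a local oscillation of John-Str\"omberg type \cite{St}. Functions on $\Omega$ are continued by $0$. Let $\omega(u;Q)$ be the least $t\ge0$ such that
\[
|\{(y,z)\in Q\times Q:|u(y)-u(z)|>t\}|\le\tfrac1{16}|Q|^2,
\]
and let $M^\sharp_\alpha u(x)$ be the supremum of $\omega(u;Q)$ over all $\alpha$-clear dyadic cubes containing $x$ (zero if there are none). The next lemma is a rearranged good-$\lambda$ inequality, in the spirit of \cite{BaK}.

\begin{lemma}\label{rearr}
Let $\Omega$ be a $(q,\alpha)$-John domain. There is $C=C(n,c_J)$ with the following property. For every measurable $u:\Omega\to\mathbb R$ there is $m\in\mathbb R$ such that $v=(u-m)\chi_\Omega$ satisfies
\begin{equation}\label{rearr1}
v^*(s)\le C\int_{s/C}^{|\Omega|}(M^\sharp_{2\alpha}v)^*(r)\,\frac{dr}r\qquad\text{for }0<s<|\Omega|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{john}, $d_{q,\alpha}(x_0)\ge\frac12c_J\diam\Omega$. Set $Q_0=Q(x_0,\frac14c_J\diam\Omega)$ and $J=4/c_J$, and let $m$ be a median of $u$ on $Q_0\cap\Omega$. Given $x\in\Omega$, consider the cubes $Q(\gamma(t),c_Jt/2)$, followed by concentric cubes leading to $Q_0$. They form a continuous path of $\alpha$-clear cubes $Q$, which shrinks to $x$ at one end, and along which $x\in JQ$.

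Let $t\ge\tau\ge0$, $E=\{v>t\}$ and $\mu(t)=|E|$. Since $|E\cap Q_0|\le\frac12|Q_0|$, the path of any density point of $E$ contains a cube $Q$ with $|E\cap Q|=\frac12|Q|$. Vitali's lemma yields disjoint cubes $Q_i$ of this kind such that $|E|\le(5J)^n\sum|Q_i|$. Choose dyadic cubes $Q_i'\subset Q_i$ with $|Q_i'|\ge\frac9{10}|Q_i|$. They are $2\alpha$-clear, and both $E$ and its complement fill at least $\frac25$ of each of them.

If $\omega(v;Q_i')\le\tau$, then $\{v\le t-\tau\}$ fills at most $\frac5{32}$ of $Q_i'$, and hence $\{t-\tau<v\le t\}$ fills at least $\frac15$ of it. Otherwise, $Q_i'\subset\{M^\sharp_{2\alpha}v>\tau\}$. Thus $\mu(t)\le C\big(\mu(t-\tau)-\mu(t)+|\{M^\sharp_{2\alpha}v>\tau\}|\big)$, whence
\[
\mu(t)\le b\,\mu(t-\tau)+|\{M^\sharp_{2\alpha}v>\tau\}|,\qquad b=\tfrac C{1+C}<1.
\]
Fix $\lambda>1$ and $\delta\in(0,1)$ with $b\lambda+\delta=1$. We infer that $v_+^*(s)\le v_+^*(\lambda s)+(M^\sharp_{2\alpha}v)^*(\delta s)$. Iterate until $\lambda^ks\ge|\Omega|$, and bound the sum by an integral. The same argument for $v_-$ completes the proof.
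\end{proof}

Fix $\psi\in C_0^\infty(-\frac14,\frac14)$ with $\int\psi=1$. If $Q$ has centre $z$ and side $\ell$, set $\psi_Q(x)=\prod_i\ell^{-1}\psi((x_i-z_i)/\ell)$ and $\langle u\rangle_Q=\int u\psi_Q$. We need a standard weak type estimate.

\begin{lemma}\label{weak}
Let $0<\kappa<\frac12$. If $u,\F,\mathbf r\in L^1(Q)$ and $\nabla u=\Div\F+\mathbf r$ in the interior of $Q$, then
\[
|\{x\in(1-\kappa)Q:|u-\langle u\rangle_Q|>t\}|\le\frac{C(n,\kappa)}t\int_Q\big(|\F|+\ell(Q)|\mathbf r|\big)dx\qquad\text{for }t>0.
\]
\end{lemma}

\begin{proof}
Let $\ell(Q)=1$, and call $N$ the last integral. After mollifying and cutting off, we may assume that $\F,\mathbf r\in C_0^\infty(Q)$, and that the equation holds in $(1-\frac\kappa2)Q$. Let $u_1$ be the Newtonian potential solving $\Delta u_1=\Div(\Div\F+\mathbf r)$. By Calder\'on-Zygmund theory, $|\{x\in Q:|u_1|>t\}|\le CN/t$. Integration by parts gives $|\int u_1\phi|\le C_\phi N$ for every $\phi\in C_0^\infty(Q)$. The function $h=u-u_1$ is harmonic in $(1-\frac\kappa2)Q$, and $\nabla h=\Div\F+\mathbf r-\nabla u_1$ there. Testing against translates of a fixed radial mollifier shows that $|\nabla h|\le CN$ in $(1-\kappa)Q$. Since $|\langle u_1\rangle_Q|\le CN$, we obtain $|u-\langle u\rangle_Q|\le|u_1|+CN$ in $(1-\kappa)Q$, and the claim follows.
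\end{proof}

The following result is the heart of the paper. It makes no assumption on $\Omega$. The device of making one derivative of a cut-off function small, at the expense of the others, is reminiscent of an approximation lemma of Bourgain and Brezis \cite{BB}. The energy in Step 3 is that of Hedberg and Wolff \cite{HW}.

\begin{props}\label{key}
Let $1<p<\infty$ and $q=p'$. There are constants $\alpha_1>0$ and $C$, depending only on $n$ and $p$, with the following property. If $u,\F\in L^p(\Omega)$, $\nabla u=\Div\F$ in $\Omega$, and $L\ge2$ is a power of $2$, then
\begin{equation}\label{key1}
\int_{\rn}(M^\sharp_{\alpha_1}u)^p\,dx\le CL^p\int_\Omega|\F|^p\,dx+C\frac{\log L}L\int_\Omega|u|^p\,dx.
\end{equation}
Moreover, for every $\alpha_1$-clear dyadic cube $Q$,
\begin{equation}\label{key2}
\omega(u;Q)^p\le CL^p\fint_{3Q}|\F|^p+C\frac{\log L}L\fint_{3Q}|u|^p.
\end{equation}
\end{props}

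\begin{proof}
Fix one lattice, and a finite family $\mathcal Q$ of its $\alpha_1$-clear cubes. By monotone convergence, it suffices to estimate $\max_{Q\in\mathcal Q}\omega(u;Q)\chi_Q$. Set
\[
G=|u|+L|\F|,\qquad\theta=\frac1{160n}.
\]
A \emph{$j$-box} of width $w=w(T)$ is a product $T$ of intervals of the lattice, the $j$-th of length $Lw$ and the others of length $w$. Two $j$-boxes are nested or disjoint. A cube $Q$ is the union of $L^{n-1}$ $j$-boxes of width $\ell(Q)/L$, which we call its \emph{$j$-rows}.

For each $Q\in\mathcal Q$ fix a function $\eta^Q$ witnessing that $\Theta_q(Q)<\alpha_1$. Choose a small side length $w_0$ of the lattice, and call \emph{marked} the boxes of width $w_0$ whose closure meets $\rn\setminus\Omega$. If $w_0$ is small enough, then $Lw_0<\ell(Q)$, and $\eta^Q\ge1$ on all marked boxes contained in $Q$, for every $Q\in\mathcal Q$. Only cubes and boxes of width at least $w_0$ are considered below.

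Given $Q\in\mathcal Q$ and $\tau>0$, assign to each $j$-box $T\subset Q$ the cost
\[
h(T)=\begin{cases}\tau\,w(T)^{n-1}&\text{if $T$ is a $j$-row of $Q$,}\\ w(T)^{n-1}\fint_{3T}G&\text{otherwise.}\end{cases}
\]
Let $H_j(Q,\tau)$ be the least total cost of a family of $j$-boxes in $Q$ covering all marked $j$-boxes in $Q$.

\smallskip\noindent\emph{Step 1. If $\tau\ge L\fint_Q|\F|$ and $H_j(Q,\tau)\le\theta\tau\ell(Q)^{n-1}$ for every $j$, then $\omega(u;Q)\le C_0\tau$, where $C_0=C_0(n)$.}

Write $\ell=\ell(Q)$ and $w=\ell/L$. For each $j$ fix an optimal cover. Call a $j$-row \emph{discarded} if it belongs to this cover, and \emph{retained} otherwise. The proportion of discarded $j$-rows is at most $\theta$. For every other box $T$ of the cover, take a smooth function $0\le\zeta_T\le1$, equal to $1$ on $2T$ and supported in $3T$, with
\[
|\nabla\zeta_T|\le\frac C{w(T)},\qquad|\partial_j\zeta_T|\le\frac C{Lw(T)}.
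\]
Set $\eta_j=\min\{1,\sum_T\zeta_T\}$. If $\varphi$ is a test function supported in the interior of a retained $j$-row, then $\varphi(1-\eta_j)$ is compactly supported in $\Omega$. Hence, in the interior of such a row,
\begin{equation}\label{neweq}
\partial_ju=\Div\big((1-\eta_j)\F^j+\eta_ju\,e_j\big)+r_j,\qquad r_j=\F^j\cdot\nabla\eta_j-u\,\partial_j\eta_j.
\end{equation}
Since $|3T|=3^nLw(T)^n$ and $Lw(T)\le\ell$, the definition of $G$ gives
\begin{equation}\label{err}
\int\eta_j|u|+\ell\int|r_j|\le C\ell\sum_Th(T)\le C\tau|Q|.
\end{equation}

Divide $Q$ into cells, namely cubes of side $w$. If two cells $a,b$ lie in the same retained $j$-row $S$, then $\psi_a-\psi_b=\partial_j\varphi$ for a test function $\varphi$ in the interior of $S$ with $|\varphi|+w|\nabla\varphi|\le Cw^{1-n}$. Thus, by \eqref{neweq},
\[
|\langle u\rangle_a-\langle u\rangle_b|\le Cw^{-n}\int_S|\F|+Cw^{-n}\int_{a\cup b}\eta_j|u|+Cw^{1-n}\int_S|r_j|.
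\]
By \eqref{err}, the average of the right-hand side over all pairs of cells in a common $j$-row is at most $C(L\fint_Q|\F|+\tau)\le C\tau$.

Call a cell \emph{good} if all $n$ rows through it are retained. Apply Lemma \ref{weak}, with $\kappa=\theta$, to the system \eqref{neweq} in each good cell, and sum. By \eqref{err},
\[
\sum_{a\text{ good}}|\{x\in(1-\theta)a:|u-\langle u\rangle_a|>t\}|\le C\tau|Q|/t.
\]

Now choose $(y,z)$ uniformly in $Q\times Q$, and let $a\ni y$ and $b\ni z$ be cells. Let $c_j$ be the cell having its first $j$ coordinates from $b$, and the others from $a$. Then $c_0=a$, $c_n=b$, and $(c_{j-1},c_j)$ is uniformly distributed among the pairs of cells in a common $j$-row. Outside an event of probability $5n\theta=\frac1{32}$, these $n$ rows are retained, $a$ and $b$ are good, $y\in(1-\theta)a$ and $z\in(1-\theta)b$. The last two estimates and Markov's inequality show that $|u(y)-u(z)|>(n+2)t$ with probability at most $\frac1{32}+C\tau/t$. Step 1 follows.

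\smallskip\noindent\emph{Step 2. Measures and stopping cubes.}
We may assume that $\tau_Q=\omega(u;Q)/(2C_0)>0$ for all $Q\in\mathcal Q$. The cubes with $\tau_Q<L\fint_Q|\F|$, and those with $\tau_Q<L^{-1}\fint_{Q'}G$ for some cube $Q'\supset Q$, contribute at most $C(LM\F+L^{-1}MG)$ pointwise. This is admissible in \eqref{key1}. By Step 1, each remaining cube satisfies $H_j(Q,\tau_Q)>\theta\tau_Q\ell(Q)^{n-1}$ for some $j$. We may therefore assume that this happens with the same $j$ for all $Q\in\mathcal Q$, and that
\begin{equation}\label{big}
\tau_Q\ge L^{-1}\fint_{Q'}G\qquad\text{for every cube }Q'\supset Q.
\end{equation}
From now on, boxes are $j$-boxes. For a measure $\nu$, put $D\nu(R)=\nu(R)/\ell(R)^{n-1}$ for cubes, and $D\nu(T)=\nu(T)/w(T)^{n-1}$ for boxes.

By the max-flow min-cut theorem for finite trees, there is a measure on $Q$ of mass $H_j(Q,\tau_Q)$, whose value on each box $T$ is at most $h(T)$, and which is a combination of Lebesgue measures on marked boxes. A multiple $\nu_Q$ of it satisfies
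\begin{equation}\label{frost}
\begin{gathered}
D\nu_Q(Q)=\theta\tau_Q,\qquad D\nu_Q(R)\le\tau_Q\ \text{ if $R\subset Q$ and }\ell(R)\ge\ell(Q)/L,\\
D\nu_Q(T)\le\fint_{3T}G\ \text{ if $T\subset Q$ and }w(T)<\ell(Q)/L.
\end{gathered}
\end{equation}
The second property holds because $R$ meets $(L\ell(R)/\ell(Q))^{n-1}$ rows.

Declare the maximal cubes of $\mathcal Q$ to be stopping cubes. The children of a stopping cube $Q$ are the maximal cubes $Q'\in\mathcal Q$, $Q'\subsetneq Q$, such that
\begin{equation}\label{stop}
\theta\tau_{Q'}\ge2\max\{\tau_Q,D\nu_Q(Q')\}.
\end{equation}
They are stopping cubes as well. Let $\mathcal R(Q)$ be the family of lattice cubes in $Q$ which are not contained in a child of $Q$. Summing over all stopping cubes, set
\[
X=\sum_Q\tau_Q^p|Q|,\qquad Y=\sum_QY_Q,\qquad Y_Q=\sum_{R\in\mathcal R(Q)}D\nu_Q(R)^p|R|.
\]
A cube of $\mathcal Q$ which is not a stopping cube belongs to $\mathcal R(Q)$, and violates \eqref{stop}, for the smallest stopping cube $Q$ containing it. Consequently,
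\begin{equation}\label{XY}
\int\Big(\max_{Q\in\mathcal Q}\tau_Q\chi_Q\Big)^pdx\le C(X+Y).
\end{equation}

\smallskip\noindent\emph{Step 3. One has $X\le C\alpha_1^{p-1}Y$.}
For a measure $\nu$ on $Q$, let $\mathcal W_Q(\nu)=\sum_{R\subset Q}D\nu(R)^p|R|$. Assume that $\nu$ is a combination of Lebesgue measures on marked boxes, and put $f=|\nabla\eta^Q|$. By telescoping averages down to side $w_0$,
\[
\nu(Q)\le\int\eta^Qd\nu\le\nu(Q)\fint_Q|\eta^Q|+C\sum_{R\subset Q}\nu(R)\ell(R)\fint_Rf.
\]
Let $P$ run over the principal cubes of $f$, obtained by starting from $Q$ and stopping whenever the average of $f$ more than doubles. Then $\sum_P(\fint_Pf)^q|P|\le C\int f^q$, by the maximal theorem. Since $\sum_{R\subset P}\nu(R)\ell(R)\le2D\nu(P)|P|$, the last sum in the display is at most
\[
4\sum_PD\nu(P)|P|\fint_Pf\le C\|f\|_{L^q}\mathcal W_Q(\nu)^{1/p}.
\]
By the choice of $\eta^Q$, it follows that
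\begin{equation}\label{wolff}
D\nu(Q)^p|Q|\le C\alpha_1^{p-1}\mathcal W_Q(\nu).
\end{equation}

Starting from the smallest stopping cubes, define $\widetilde\nu_Q$ to be $\nu_Q$ outside the children of $Q$, and $s_{Q'}\widetilde\nu_{Q'}$ on each child $Q'$, where $s_{Q'}=\nu_Q(Q')/\nu_{Q'}(Q')$. Then $\widetilde\nu_Q(R)=\nu_Q(R)$ for $R\in\mathcal R(Q)$, and $s_{Q'}\le\frac12$ by \eqref{stop}. Hence
\[
\mathcal W_Q(\widetilde\nu_Q)\le Y_Q+2^{-p}\sum_{Q'\text{ child of }Q}\mathcal W_{Q'}(\widetilde\nu_{Q'}).
\]
Summation gives $\sum_Q\mathcal W_Q(\widetilde\nu_Q)\le2Y$. Step 3 follows from \eqref{wolff} applied to each $\widetilde\nu_Q$.

\smallskip\noindent\emph{Step 4. One has $Y\le2X+CL^{-1}\log L\int G^p$.}
The cubes $R$ with $D\nu_Q(R)\le\tau_Q$ contribute to $Y_Q$ at most
\[
\tau_Q^{p-1}\sum_{R\subset Q}\nu_Q(R)\ell(R)\le2\tau_Q^p|Q|.
\]
Any other $R\in\mathcal R(Q)$ has side less than $\ell(Q)/L$, by \eqref{frost}. Let $T(R)\subset Q$ be the box of width $\ell(R)$ containing it. For $t\in2^{\mathbb Z}$, let $\mathcal T(Q,t)$ be the family of the boxes $T$ so obtained for which $t<D\nu_Q(T)\le2t$, and let $U(Q,t)$ be their union. This family is empty unless $\tau_Q<2t$.

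The cubes $R$ with a given $T(R)=T$ contribute at most
\[
D\nu_Q(T)^pw(T)^n=L^{-1}D\nu_Q(T)^p|T|.
\]
Inside a maximal box $T_0$ of $\mathcal T(Q,t)$, the boxes of this family of width $2^{-i}w(T_0)$ have total measure at most $2^{1-i}|T_0|$, as is seen on comparing masses. Hence $\sum_{T\in\mathcal T(Q,t)}|T|\le4|U(Q,t)|$, and
\begin{equation}\label{Y}
Y\le2X+\frac CL\sum_tt^p\sum_Q|U(Q,t)|.
\end{equation}
By \eqref{frost}, $U(Q,t)\subset\{M_jG>t\}$, where $M_j$ is the maximal operator over all translates and dilates of a box. A linear change of variables shows that $M_j$ has the same norm in $L^p$ as $M$.

It remains to bound the overlap of the sets $U(Q,t)$ for fixed $t$. Suppose that $x\in U(Q_i,t)$ for stopping cubes $Q_1\supsetneq\dots\supsetneq Q_k$, with $k\ge2$. Take $T=T(R)\in\mathcal T(Q_1,t)$ containing $x$. Since $R\in\mathcal R(Q_1)$, the box $T$ is not contained in $Q_2$. As it meets $Q_2$, we have $\ell(Q_2)<Lw(T)$. Thus the cube concentric with $T$ of side $3Lw(T)$ contains $Q_2\cup3T$. The average of $G$ over it is at least $L^{1-n}t$, and \eqref{big} gives $\tau_{Q_2}\ge L^{-n}t$. On the other hand, $2^{k-2}\tau_{Q_2}\le\tau_{Q_k}<2t$. Therefore $k\le3+n\log_2L$, and Step 4 follows from \eqref{Y}.

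\smallskip
If $\alpha_1=\alpha_1(n,p)$ is small, Steps 3 and 4 yield $X+Y\le CL^{-1}\log L\int G^p$. With \eqref{XY}, this proves \eqref{key1}. When $\mathcal Q=\{Q\}$, the argument can be run with $G\chi_{3Q}$ in place of $G$, and gives \eqref{key2}.
\end{proof}

We turn to necessity. The Hardy inequality below is known. It was proved for $q=2$, $n\ge3$, in \cite{CXYYZ}, and for general $q$ in \cite{CFXYYZ,Ha}. We include a short proof, based on an absorption argument of Wannebo \cite{Wa}.

\begin{lemma}\label{hardy}
Let $1<q<\infty$ and $0<\alpha\le\frac12$. Then $\|\varphi/d_{q,\alpha}\|_{L^q(\Omega)}\le C(n,q,\alpha)\|\nabla\varphi\|_{L^q(\Omega)}$ for every $\varphi\in C_0^\infty(\Omega)$.
\end{lemma}

\begin{proof}
For $2^{-k}\le2\diam\Omega$, let $\mathcal N_k$ be the family of standard dyadic cubes $Q$ of side $2^{-k}$ with $\Theta_q(3Q)\ge3^{-n}\alpha$. Put $\phi_Q=(2^k\operatorname{dist}(\cdot,\rn\setminus5Q))^q$. Inequality \eqref{mazya} on $3Q$, and the distance-weighted Poincar\'e inequality \cite{BS} on the cube $5Q$, give
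\[
2^{kq}\int_{5Q}|\varphi|^q\le C\int\phi_Q|\nabla\varphi|^q
\]
for Lipschitz $\varphi$ compactly supported in $\Omega$. Define $\phi_k=\sum_{Q\in\mathcal N_k}\phi_Q$, $g_k=\sum_{i\le k}\phi_i$ and $g=\lim g_k$. For $x\in\Omega$, let $W(x)$ be the largest $2^k$ such that $x\in5Q$ for some $Q\in\mathcal N_k$. Then $W$ is locally bounded in $\Omega$, and $W\ge1/(2d_{q,\alpha})$ by \eqref{mono}. Moreover, $\phi_k\le C$, $|\nabla g_k|\le C2^k$ and $|\nabla g|\le CW$.

For $0<\varepsilon<1$, the function $e^{\varepsilon g_k}$ is comparable to a constant on $5Q$, if $Q\in\mathcal N_k$. Hence
\[
\int|W\varphi|^qe^{\varepsilon g}\le C\int|\nabla\varphi|^q\sum_k\phi_ke^{\varepsilon g_k}\le\frac C\varepsilon\int|\nabla\varphi|^qe^{\varepsilon g}.
\]
Replacing $\varphi$ with $\varphi e^{-\varepsilon g/q}$ yields $\int|W\varphi|^q\le C\varepsilon^{-1}\int|\nabla\varphi|^q+C\varepsilon^{q-1}\int|W\varphi|^q$. Choose $\varepsilon$ small.
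\end{proof}

\begin{lemma}\label{core}
There is $\Lambda=\Lambda(n,q)\ge2^n$ with the following property. If $\Lambda\beta\le\frac12$ and $2Q$ is $\beta$-clear, then there is a set $Q^\circ\subset Q$, with $|Q^\circ|\ge\frac45|Q|$, any two points of which are joined by a polygonal line of length at most $2n\ell(Q)$ contained in $\{y\in Q\cap\Omega:d_{q,\Lambda\beta}(y)\ge\ell(Q)/2\}$.
\end{lemma}

\begin{proof}
Let $\ell(Q)=1$, and let $\eta$ witness that $\Theta_q(2Q)<\beta$. Given $\mu\ge1$, let $Z$ be the set of $y\in Q$ such that $\int_{Q(y,r)}|\nabla\eta|^q>\mu\beta r^{n-1}$ for some $r\le1$. By Vitali's lemma, each coordinate projection of $Z$ has $(n-1)$-dimensional measure at most $C/\mu$. Fix $\mu$ so that this is at most $\frac1{10n}$.

If $y\in Q\setminus Z$, then $r^q\fint_{Q(y,r)}|\nabla\eta|^q\le\mu\beta r^{q-1}$ for $r\le1$. Since $q>1$, the Poincar\'e inequality and telescoping give
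\[
\fint_{Q(y,r)}\big(|\eta|^q+r^q|\nabla\eta|^q\big)\le C\mu\beta\qquad\text{for }r\le1.
\]
Hence $|\eta(y)|^q\le C\mu\beta$. On multiplying $\eta$ by a cut-off function, we also get $\Theta_q(Q(y,r))\le C\mu\beta$ for $r\le\frac12$. If $\Lambda>C\mu$, then $y\in\Omega$ and $d_{q,\Lambda\beta}(y)\ge\frac12$.

Join $y$ to $z$ by changing the coordinates one at a time. This polygonal line meets $Z$ for a proportion at most $\frac1{10}$ of the pairs $(y,z)\in Q\times Q$. Let $Q^\circ$ consist of those $y$ for which it avoids $Z$ for more than half of the points $z$. Then $|Q^\circ|\ge\frac45$, and any two points of $Q^\circ$ are joined through a common $z$.
\end{proof}

When $q>n$, the next result shows that the Poincar\'e inequality with weight $\rho$ implies the John condition. Under the separation property, and for power functions, this is contained in \cite[Theorem 2.1]{JKK}.

\begin{props}\label{poinc}
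Let $1<q<\infty$, $\Lambda^2\alpha\le\frac12$ and $d=d_{q,\alpha}$. Assume that, for some Young function $A$,
\begin{equation}\label{P}
\|u-u_\Omega\|_{L^A(\Omega)}\le C\|d\,\nabla u\|_{L^A(\Omega)}
\end{equation}
for all bounded, locally Lipschitz functions $u$. Then $\Omega$ is a $(q,\Lambda^2\alpha)$-John domain.
\end{props}

\begin{proof}
Fix $Q_*=Q(x_0,r_*)$ with $Q(x_0,20r_*)\subset\Omega$. For functions vanishing on $Q_*$, the term $u_\Omega$ can be dropped from \eqref{P}, on changing the constant. All constants below are independent of $x$ and $r$.

Let $x\in\Omega$ and $r\le2r_*$ satisfy $d(x)>8r$, and put $Q=Q(x,r)$. Set $V=\{d>16r\}$ if $r<r_*$, and $V=Q_*$ otherwise. In either case $V\supset Q_*$, $d>8r$ on $V$, and $d\le C_1r$ outside $V$. Let $Q^\circ$ be given by Lemma \ref{core} with $\beta=\alpha$, and define
\[
k(z)=\inf_\gamma\int_\gamma\frac{ds}d,
\]
where $\gamma$ runs over the curves in $\Omega$ from $Q^\circ$ to $z$. As $d$ is lower semicontinuous, $k$ is locally Lipschitz and $|\nabla k|\le1/d$ a.e.

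Suppose that $k\ge t_0$ on $V$, and put $E_t=\{k\le t\}$. For $t+T<t_0$, apply \eqref{P} to $\min\{1,(t+T-k)_+/T\}$. This gives $\|\chi_{E_t}\|_{L^A}\le CT^{-1}\|\chi_{E_{t+T}}\|_{L^A}$. Fix $T=2C$. Since $\|\chi_E\|_{L^A}/|E|$ is a non-increasing function of $|E|$, we obtain $|E_{t+T}|\ge2|E_t|$. On the other hand, a curve from $Q^\circ$ with $\int_\gamma ds/d<t_0$ avoids $V$, and so has length at most $C_1rt_0$. Thus
\[
2^{\lfloor t/T\rfloor}\tfrac45(2r)^n\le|E_t|\le(2r+2C_1rt_0)^n\qquad\text{for }t<t_0.
\]
This is impossible if $t_0$ is a large enough constant. Hence there is a curve $\gamma$, from some $y\in Q^\circ$ to some $z\in V$, with $\int_\gamma ds/d<t_0$. Stopping it shortly after it first enters $V$, we may assume that its length is at most $(C_1t_0+1)r$.

Let $\lambda(s)$ be the length of the part of $\gamma$ where $d\le4s$. Then
\[
\int_0^\infty\lambda(s)\frac{ds}{s^2}=4\int_\gamma\frac{ds}d<4t_0.
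\]
So $\lambda(s)<s$ for some $s\in[e^{-4t_0}r/8,r/8]$. As $d(z)>4s$, each point $\xi$ of $\gamma$ is within distance $s$ of a point where $d>4s$. By \eqref{mono}, $Q(\xi,2s)$ is $2^n\alpha$-clear.

We now move a cube continuously. Shrink $Q(x,r)$ to $Q(x,r/2)$, translate it to $Q(y,r/2)$, shrink it to $Q(y,s)$, and translate it along $\gamma$ to $Q(z,s)$. Finally, expand it to $Q(z,2r)$ if $r<r_*$. If $r\ge r_*$, expand it to $Q(z,r_*)$ and translate it to $Q_*$. The double of every cube on this path is $\Lambda\alpha$-clear, by \eqref{mono}, the bounds $d(x)>8r$, $d_{q,\Lambda\alpha}(y)\ge r$, $d(z)>8r$, and the choice of $s$. All sides lie in $[r/C,Cr]$, and the centres travel a distance at most $Cr$. So we can extract a chain of at most $C$ of these cubes, with the same end cubes, such that
\[
|Q_i\cap Q_{i+1}|\ge\tfrac12\max\{|Q_i|,|Q_{i+1}|\}.
\]

Given any $x\in\Omega$, start with $r=\min\{\rho(x)/9,r_*\}$. As long as $r<r_*$, the construction can be repeated with $(z,2r)$ in place of $(x,r)$. We thus obtain a chain from $Q(x,r)$ to $Q_*$, with $\sum_{m\le i}\ell(Q_m)\le C\ell(Q_i)$ for every $i$. Apply Lemma \ref{core}, with $\beta=\Lambda\alpha$, to each $Q_i$. Consecutive sets $Q_i^\circ$ intersect. Join $x$ to the first of them by a segment, follow the polygonal lines through these intersections, and end with a segment to $x_0$. On the part of this curve corresponding to $Q_i$, one has $d_{q,\Lambda^2\alpha}\ge\ell(Q_i)/2$, and the length covered is at most $C\ell(Q_i)$. This is \eqref{john}.
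\end{proof}

\begin{proof}[Proof of Theorem \ref{mainp}]
The equivalence of (i) and (ii) is the closed range theorem for the divergence operator. Trivially, (iv) implies (iii).

Assume (i). If $u$ is bounded and locally Lipschitz, then
\[
\Big|\int_\Omega u\Div\varphi\Big|\le\|d_{q,\alpha}\nabla u\|_{L^p}\|\varphi/d_{q,\alpha}\|_{L^q}\qquad\text{for }\varphi\in C_0^\infty(\Omega,\rn).
\]
By Lemma \ref{hardy}, inequality \eqref{P} holds in $L^p$ for every $\alpha$. Proposition \ref{poinc} gives (iv).

Assume (iii), with $\alpha_0=\min\{\alpha_1,1\}/2$. Given $u\in L^p(\Omega)$, take $\F$ as in \eqref{HB} and $v$ as in Lemma \ref{rearr}. Then $\nabla v=\Div\F$ in $\Omega$. By \eqref{rearr1}, the one-dimensional Hardy inequality and \eqref{key1},
\[
\|v\|_{L^p}\le C\|M^\sharp_{\alpha_1}v\|_{L^p}\le CL\|\F\|_{L^p}+C\Big(\frac{\log L}L\Big)^{1/p}\|v\|_{L^p},
\]
with $C=C(n,p,c_J)$. Choose $L$ large and absorb the last term. As $\|u-u_\Omega\|_{L^p}\le2\|v\|_{L^p}$, assertion (i) follows.
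\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $A(t)=B(t)=t^p$ satisfy \eqref{bal}, (ii) implies (iii). Next, (iii) implies (i) by Theorem \ref{mainp} and \eqref{morrey}, because $p'>n$.

Assume (i). Let $u\in L^1_{\rm loc}(\Omega)$ and $\F\in L^A(\Omega)$ satisfy $\nabla u=\Div\F$. Use Lemma \ref{rearr} with $q=n+1$, and with $\alpha$ so small that $2\alpha$-clear cubes have closure in $\Omega$. Lemma \ref{weak} gives $\omega(v;Q)\le C\fint_Q|\F|$ on these cubes, so that $M^\sharp_{2\alpha}v\le CM\F$. Since $(M\F)^*(r)\le\frac Cr\int_0^r\F^*$, inequality \eqref{rearr1} yields
\[
v^*(Cs)\le C\Big(\frac1s\int_0^s\F^*(r)\,dr+\int_s^\infty\F^*(r)\,\frac{dr}r\Big)\qquad\text{for }s>0.
\]
Under \eqref{bal}, both operators on the right are bounded from $L^A(0,\infty)$ into $L^B(0,\infty)$, with norms controlled by $c$ (see \cite{Ci} and \cite[proof of Theorem 3.8]{BC}). Therefore $u\in L^B(\Omega)$, and
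\begin{equation}\label{final}
\|u-u_\Omega\|_{L^B(\Omega)}\le2\|v\|_{L^B(\Omega)}\le C(n,c,c_J)\|\F\|_{L^A(\Omega)}.
\end{equation}
The first condition in \eqref{bal} forces $A(t)/t\to\infty$ as $t\to\infty$. Thus $\widetilde A$ is finite-valued, \eqref{HB} applies, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $q_1<q$, a cut-off and H\"older's inequality give $\Theta_{q_1}(Q)\le C\Theta_q(Q)^{q_1/q}$. So property (iv) of Theorem \ref{mainp} passes from $q$ to $q_1$. This and Theorem \ref{main} prove the first two assertions.

Let $p_\Omega<p<p_1$. The operator $f\mapsto(M|f|^p)^{1/p}$ is bounded in $L^A$, and so is the integral operator in \eqref{rearr1}. Given $u\in L^A(\Omega)$, take $\F$ and $v$ as before. By \eqref{rearr1} and \eqref{key2},
\[
\|v\|_{L^A}\le CL\|\F\|_{L^A}+C(L^{-1}\log L)^{1/p}\|v\|_{L^A},
\]
and we conclude by absorption.

Finally, let $p_2<p<p_\Omega$ and $q=p'$. By \eqref{mazya} on $Q(x,d_{q,\alpha}(x))$, and telescoping, $|\varphi|\le Cd_{q,\alpha}(M|\nabla\varphi|^q)^{1/q}$ for $\varphi\in C_0^\infty(\Omega)$. Since $\widetilde A(t)/t^{p_2'}$ is non-decreasing and $q<p_2'$, it follows that $\|\varphi/d_{q,\alpha}\|_{L^{\widetilde A}}\le C\|\nabla\varphi\|_{L^{\widetilde A}}$. If \eqref{orl} held with $B=A$ for $u\in L^A(\Omega)$, then \eqref{P} would hold for every $\alpha$. Proposition \ref{poinc} and Theorem \ref{mainp} would give \eqref{necas} for $p<p_\Omega$, a contradiction.
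\end{proof}

\section{The pressure in nonlinear systems of fluid mechanics}\label{sec4}

In the weak formulation of a stationary incompressible flow, stress, convection and external forces add up to a matrix field $\mathbf H$ such that
\begin{equation}\label{H}
\int_\Omega\mathbf H:\nabla\varphi\,dx=0\qquad\text{for all }\varphi\in C_0^\infty(\Omega,\rn)\text{ with }\Div\varphi=0.
\end{equation}
For non-polynomial constitutive laws, such as that of Eyring and Prandtl, $\mathbf H$ lies in an Orlicz space. The pressure was reconstructed in \cite[Theorem 4.1]{BC} under the cone property. We can now identify the domains for which this is possible.

\begin{theorem}
A bounded domain $\Omega$ is a John domain if and only if it has the following property. For every pair $A,B$ satisfying \eqref{bal} there is a constant $C$ such that each $\mathbf H\in L^A(\Omega,\mathbb R^{n\times n})$ satisfying \eqref{H} admits a unique $\pi\in L^B(\Omega)$ with $\pi_\Omega=0$, $\nabla\pi=\Div\mathbf H$, and
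\begin{equation}\label{press}
\int_\Omega B(|\pi|)\,dx\le\int_\Omega A(C|\mathbf H-\mathbf H_\Omega|)\,dx.
\end{equation}
\end{theorem}

\begin{proof}
Let $\Omega$ be a John domain. By de Rham's theorem, $\Div\mathbf H=\nabla\pi$ for a distribution $\pi$, unique up to a constant. By \cite[Theorem 4.1]{BC}, applied on balls, $\pi\in L^1_{\rm loc}(\Omega)$. Thus \eqref{final} holds for $u=\pi$ and $\F=\mathbf H-\mathbf H_\Omega$, and we may normalize $\pi_\Omega=0$. As in \cite{BC}, the modular form follows by scaling: \eqref{final} holds with the same constant for $\lambda A$ and $\lambda B$, and we let $1/\lambda$ decrease to the right-hand side of \eqref{press}, when this is finite.

Conversely, let $1<p<n'$ and $u\in L^p(\Omega)$. The field $\F$ from \eqref{HB} satisfies \eqref{H}, and its pressure is $u-u_\Omega$. Hence \eqref{press}, with $A(t)=B(t)=t^p$, implies \eqref{necas}. By Theorem \ref{main}, $\Omega$ is a John domain.
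\end{proof}

\end{document}
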